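\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ob}{\mathbf{o}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\title[Critical metrics of the $L^2$-norm of the curvature]{Critical metrics of the $L^2$-norm of the curvature\\ beyond the Hitchin--Thorpe inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

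\begin{abstract}
We construct closed Riemannian $4$-manifolds which are critical for the $L^2$-norm of the curvature tensor, have positive scalar curvature, and are not Einstein. Such metrics exist on $N\CP^2\#kN\overline{\CP}{}^2$ for every $k\geqslant2$ and every large $N$. This includes simply connected manifolds which carry no Einstein metric and on which the functional has no minimizer. The same existence result holds for the $L^2$-norm of the Ricci tensor, and for $\int|W|^2+t\int R^2$ whenever $t$ avoids an explicit discrete set.

The metrics are obtained by gluing Burns metrics of both orientations to the round sphere. The scalar curvature of the sphere obstructs the gluing of a single one. We arrange a large number of them so that the obstruction at each bubble is cancelled by the Weyl curvature of the others.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

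\section*{Introduction}

On a closed $4$-manifold $M$, the functional
$$\mathcal R(g):=\int_M|\Rm_g|^2\,dv_g$$
is invariant under scaling, and plays for metrics the role of the Yang--Mills energy. Write $W^\pm$ for the two halves of the Weyl tensor, $E$ for the traceless Ricci tensor and $R$ for the scalar curvature. The formulas for the Euler characteristic $\chi$ and the signature $\tau$ give
$$\mathcal R(g)=32\pi^2\chi+4\int_M|E|^2=-32\pi^2(\chi\pm3\tau)+\int_M\Big(4|W^\pm|^2+\frac{R^2}{3}\Big).$$
Two classes of metrics are therefore absolute minimizers: the Einstein metrics, and the scalar-flat metrics which are half conformally flat.

The problem of determining the critical points of $\mathcal R$ goes back to Berger \cite{ber}, see also \cite[Chapter 4.H]{bes}. In dimension $3$, the normalized functional has a critical point on $\Sph^3$ which is not Einstein \cite{lam}. On closed $4$-manifolds, all the critical metrics that we know of in the literature belong to the two classes above. This leaves two questions. Must a critical metric with nonzero scalar curvature be Einstein? Is every critical metric a minimizer? The Yang--Mills version of the second one was settled by Sibner, Sibner and Uhlenbeck \cite{ssu}.

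In this paper we answer both questions in the negative.

\subsection*{Critical metrics on manifolds without Einstein metrics}

For integers $N$ and $k$, we denote
$$M_{N,k}:=N\CP^2\,\#\,kN\overline{\CP}{}^2 .$$

\begin{thm}[Corollary \ref{cor Rm}]\label{intro Rm}
For every $k\geqslant2$ and every large enough $N$, the manifold $M_{N,k}$ carries a smooth critical metric of $\mathcal R$ which has constant positive scalar curvature and is not Einstein.
\end{thm}

We have $2\chi-3|\tau|=4+(5-k)N$ on $M_{N,k}$. For $k\geqslant6$ and $N\geqslant5$, the Hitchin--Thorpe inequality thus rules out any Einstein metric. In fact $|\tau|/\chi$ comes arbitrarily close to $1$ among our examples. Moreover, LeBrun \cite{leb} proved that $\mathcal R$ has no minimizer on $j\CP^2\#l\overline{\CP}{}^2$ when $j\geqslant2$ and $l\geqslant9j$. For $k\geqslant9$, we therefore obtain critical points of a functional whose infimum is not attained.

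\begin{rem}
Many new Einstein $4$-manifolds have been found recently, for instance in \cite{cs,ozu26}. They minimize $\mathcal R$ and satisfy the Hitchin--Thorpe inequality, so they do not bear on the two questions above.
\end{rem}

\subsection*{General quadratic functionals}

Up to a factor and a topological term, a combination of $\int|W|^2$, $\int|\Ric|^2$ and $\int R^2$ is either $\int R^2$ or one of the functionals
$$\cB_t(g):=\int_M|W|^2\,dv+t\int_MR^2\,dv,\qquad t\in\RR.$$
The value $t=\frac16$ corresponds to $\mathcal R$, and $t=\frac23$ to $\int|\Ric|^2$. Einstein metrics and scalar-flat Bach-flat metrics are critical for every $t$. K\"ahler metrics of constant scalar curvature are critical for $t=-\frac13$ \cite{der}.

The closest earlier work is that of Gursky and Viaclovsky \cite{gv16}. They construct critical metrics of $\cB_t$ on connected sums of a few Einstein manifolds, and they remove the obstruction to the gluing by treating $t$ as an unknown. Their metrics are thus critical for some undetermined $t$ near certain negative values. In our result, $t$ is prescribed and may have either sign.

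\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $t$ be a real number with
\begin{equation}\label{hyp t}
t\neq0\qquad\text{and}\qquad t\neq\frac{(l+1)(l+2)}{12}\quad\text{for all integers } l\geqslant2 .
\end{equation}
For every $k\geqslant2$ and every large enough $N$, there is a smooth critical metric $g_N$ of $\cB_t$ on $M_{N,k}$ which has scalar curvature $12$ and is neither Einstein nor Bach-flat.
\end{thm}

Condition \eqref{hyp t} allows every nonzero $t<1$. The positive values that it excludes are those at which the round sphere is a degenerate critical point.

\subsection*{Degeneration to the round sphere}

Einstein $4$-manifolds with $R=12$ and a lower volume bound have finitely many diffeomorphism types \cite{cn}. For critical metrics, the orbifold compactness theorem of Tian and Viaclovsky \cite{tv} assumes bounds on both the Sobolev constant and the $L^2$-norm of the curvature. Our examples show that the second bound does not follow from the first.

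\begin{prop}[Proposition \ref{limit}]
As $N\to\infty$, the manifolds $(M_{N,k},g_N)$ satisfy a uniform Sobolev inequality and converge to the round $\Sph^4$ in the Gromov--Hausdorff sense, while $b_2(M_{N,k})\to\infty$.
\end{prop}

\subsection*{Cancelling an obstruction}

Our starting point is Ozuch's analysis of the desingularization of Einstein orbifolds \cite{ozu2}, which builds on Biquard's \cite{biq}. There, the equation is first solved modulo obstructions, with estimates which are uniform in the gluing scales. The obstructions are then computed by pairing the quadratic terms of the metric around a bubble with the deformations of that bubble. On a spherical orbifold, the deformation coming from the scaling of the bubble gives an obstruction which never vanishes \cite[Section 8]{ozu2}.

The same happens for $\cB_t$ when one Burns metric is glued to $\Sph^4$: the obstruction is a nonzero multiple of $tR$, as in \cite[Theorem 1.1]{gv16}. However, the obstruction is linear in the curvature surrounding the bubble, and other bubbles contribute to that curvature. A Burns metric of size $d^2$ at distance $d$ contributes a term of order $1$ if its orientation is the opposite one. We therefore place $N$ bubbles along a great circle, at mutual distance $d=2\pi/N$, and a ring of $k$ oppositely oriented bubbles between any two consecutive ones. Three parameters and three obstructions remain after imposing symmetries, and the obstructions have a common zero.

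Using the number of bubbles as the large parameter is a known idea for other equations. Wang \cite{wan} glued instantons and anti-instantons along a closed geodesic to obtain nonminimal Yang--Mills connections, and rings of bubbles appear for scalar equations in \cite{wy,dmpp}.

\subsection*{Outline of the paper}

Section \ref{sec eq} introduces the equation and computes the interaction of two Burns metrics. Section \ref{sec approx} defines the approximate metrics and the weighted norms.

In Section \ref{sec models}, we invert the linearized operator on the sphere and identify its cokernel on the Burns manifold. In Section \ref{sec res}, we combine these inverses and solve the equation modulo obstructions. Our inverse loses a factor slightly larger than $N$, which the accuracy of the approximation absorbs.

The obstructions are computed in Section \ref{sec obs}. We find a zero and prove the above statements in Section \ref{sec end}.

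\section{Quadratic functionals and the Burns metric}\label{sec eq}

We fix $t$ satisfying \eqref{hyp t} and $k\geqslant2$ for the rest of the paper. We use tensor norms, $\Delta=\tr\nabla^2$, and $h^\circ$ is the traceless part of $h$. A symmetric $2$-tensor is called TT if it is traceless and divergence-free. The Euclidean metric is $g_e$, and the metric of the unit sphere $\Sph^4$ is $g_o$.

\subsection{The Euler--Lagrange operator}

Let us recall some standard formulas, see \cite{bes,gv15,gv16}. The gradient of $\cB_t$ is
\begin{equation}\label{def E}
\cE(g):=B+t\big(2\nabla^2R-2(\Delta R)g-2RE\big),
\end{equation}
where $B$ is the Bach tensor, normalized as the gradient of $\int|W|^2$:
\begin{equation}\label{Bach}
B_{ij}=-2\Delta E_{ij}-4W_{ikjl}E^{kl}+\tfrac23RE_{ij}+\tfrac23(\nabla^2R)^\circ_{ij}+(E*E)_{ij}.
\end{equation}
It is traceless, and $B(u^2g)=u^{-2}B(g)$ for positive functions $u$. For constants $\epsilon>0$, we have
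\begin{equation}\label{identities}
\dv_g\cE(g)=0,\qquad \tr_g\cE(g)=-6t\Delta R,\qquad \cE(\epsilon^2g)=\epsilon^{-2}\cE(g).
\end{equation}

We denote by $P_g$ the linearization of $\cE$ at $g$, and by $B'$ and $R'$ those of $B$ and $R$. If $\cE(g)=0$, then $P_g$ is formally self-adjoint, vanishes on $g$ and on all $\cL_Xg$, and takes divergence-free values. If $B(g)=0$, then $B'$ is formally self-adjoint and vanishes on all $ug+\cL_Xg$. If $g$ is Einstein and $h$ is TT, then $R'h=0$, and \eqref{def E} and \eqref{Bach} give
\begin{equation}\label{lin TT}
B'h=\big(\Delta_L-\tfrac R3\big)\big(\Delta_L-\tfrac R2\big)h,\qquad P_gh=\big(\Delta_L-\tfrac R3-tR\big)\big(\Delta_L-\tfrac R2\big)h,
\end{equation}
where $\Delta_L=-\Delta+\cdots$ is the Lichnerowicz Laplacian. On $\RR^4$, the operator $P_{g_e}$ has constant coefficients, is homogeneous of order $4$, and satisfies
\begin{equation}\label{flat}
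P_{g_e}h=\Delta^2h\ \text{ if $h$ is TT},\qquad P_{g_e}(ug_e)=6t\,(g_e\Delta-\nabla^2)\Delta u .
\end{equation}
Since $t\neq0$, the principal symbol of $P_g$ at a covector $\zeta\neq0$ is a symmetric map whose kernel consists exactly of the tensors $\zeta\otimes v+v\otimes\zeta$. Hence the operators
\begin{equation}\label{elliptic}
h\longmapsto P_gh\pm\cL_{\Delta\dv h}\,g
\end{equation}
are elliptic.

We will not impose a gauge on the glued manifold. We add two unknowns instead, which is harmless by the next lemma.

\begin{lem}\label{gauge}
Let $g$ be a $C^{4,\alpha}$ metric on a closed connected $4$-manifold, $\xi$ a $C^1$ vector field and $\mu\in\RR$. If $\cE(g)+\cL_\xi g+\mu g=0$, then $\cE(g)=0$, the scalar curvature is constant, $B=2tRE$, and $g$ is smooth in harmonic coordinates.
\end{lem}
\begin{proof}
By \eqref{identities}, $\cE(g)$ is $L^2(g)$-orthogonal to $\cL_\xi g+\mu g$. This holds for smooth data, and then for ours by approximation. So $\cE(g)=0$. Taking the trace shows that $R$ is constant, and \eqref{def E} becomes $B=2tRE$. By \eqref{Bach}, we get $\Delta E=\Rm*E$. If $g$ is $C^{m,\alpha}$ in harmonic coordinates with $m\geqslant4$, this equation shows that $\Ric$ is $C^{m,\alpha}$, hence that $g$ is $C^{m+2,\alpha}$.
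\end{proof}

\subsection{The Burns metric}

Let $J$ be an orthogonal complex structure on $\RR^4$, and write $r=|z|$ for $z\in\RR^4$.

\begin{defn}[Burns metric]
Let $Z_J$ be the blow-up of $(\RR^4,J)$ at the origin. The Burns metric on $Z_J$ is
$$g_b:=g_e+\gamma_J,\qquad \gamma_J:=r^{-4}\big(r^2g_e-z\otimes z-Jz\otimes Jz\big).$$
\end{defn}

This is a smooth complete K\"ahler metric which is scalar-flat and not Ricci-flat. It only depends on $\pm J$. Setting $r=\cot\theta$, one sees that $\hat g:=(1+r^2)^{-2}g_b$ is the Fubini--Study metric on the complement of a point $q\in\CP^2$, and that $\theta$ is the distance to $q$, see \cite[Section 2]{gv16}. Consequently $\cE(g_b)=0$, and $|W(g_b)|$ is a positive multiple of $(1+r^2)^{-2}$.

Seen from far away, a Burns metric is a point source for $P_{g_e}$. Let us describe this source.

\begin{defn}[The operator $\Omega_J$]
Let $\sigma^J(z):=Jz\otimes Jz-\frac13(r^2g_e-z\otimes z)$. For a symmetric $2$-tensor $S$ on an open subset of $\RR^4$, we define the function
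$$\Omega_JS:=2t\,(\partial_i\partial_jS_{ij}-\Delta\tr S)-\sigma^J_{ij}(\partial)S_{ij}.$$
\end{defn}
The first bracket is $R'S$ for the metric $g_e$.

\begin{lem}\label{source}
The following properties hold.
\begin{enumerate}
\item The distribution $P_{g_e}\gamma_J$ is supported at the origin, and $\langle P_{g_e}\gamma_J,S\rangle=4\pi^2(\Omega_JS)(0)$.
\item We have $\Omega_J(\cL_Xg_e)=0$ for all $X$, and $\Omega_J\big(-\frac13(r^2g_e-z\otimes z)\big)=24t$.
\item Let $J'$ be another orthogonal complex structure. On $\RR^4\setminus\{0\}$, we have $\Omega_J\gamma_{J'}=0$ if $J$ and $J'$ induce the same orientation. Otherwise,
\begin{equation}\label{interaction}
\Omega_J\gamma_{J'}=-8\,I_{J,J'},\qquad I_{J,J'}(z):=\frac{r^4-3\langle Jz,J'z\rangle^2}{r^8}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
The matrix $\sigma^J(z)$ is traceless, satisfies $\sigma^J(z)z=0$, and has harmonic entries. If $p$ is a harmonic quadratic form, then $p(\partial)f(r)=p(z)(r^{-1}\partial_r)^2f$, so that $p(\partial)\log r=-2pr^{-4}$. Together with $\nabla^2\log r=r^{-2}g_e-2r^{-4}z\otimes z$, this gives the identity of distributions
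\begin{equation}\label{decomp}
\gamma_J=\tfrac12\sigma^J(\partial)\log r+\tfrac13\nabla^2\log r+\tfrac13r^{-2}g_e .
\end{equation}
The first term is TT, and the second is a Lie derivative of $g_e$. Since $\Delta\log r=2r^{-2}$ and $\Delta r^{-2}=-4\pi^2\delta_0$, \eqref{flat} yields
$$P_{g_e}\gamma_J=-4\pi^2\sigma^J(\partial)\delta_0+8\pi^2t\,(\nabla^2-g_e\Delta)\delta_0,$$
which is (1).

The operator $S\mapsto\sigma^J_{ij}(\partial)S_{ij}$ vanishes on all $ug_e+\cL_Xg_e$. It therefore vanishes on $z\otimes z$, because $\cL_{r^2z}g_e=2r^2g_e+4z\otimes z$. Moreover, $R'$ vanishes on $\cL_Xg_e$ and equals $12$ on $-\frac13(r^2g_e-z\otimes z)$. This proves (2).

Away from the origin, \eqref{decomp} gives $R'\gamma_{J'}=0$. Set $p(z):=\langle Jz,J'z\rangle$. We have $\langle\sigma^J,\sigma^{J'}\rangle=p^2-\frac13r^4$ and $\Delta^2\log r=0$ there, hence
$$\Omega_J\gamma_{J'}=-\tfrac12\,p(\partial)^2\log r .$$
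If the orientations agree, then $p$ is a multiple of $r^2$ and this vanishes. If they do not, then $J$ and $J'$ commute, and $p(z)=\langle Az,z\rangle$ where $A=-JJ'$ is symmetric, traceless and satisfies $A^2=\mathrm{Id}$. The Leibniz rule then gives
$$\Omega_J\gamma_{J'}=p(\partial)(pr^{-4})=8r^{-4}-16r^{-4}+24p^2r^{-8},$$
which is \eqref{interaction}.
\end{proof}

\begin{rem}
If $g_e+S$ is a K\"ahler metric in normal coordinates, with complex structure $J$ at the origin, then $(\Omega_JS)(0)=2(t+\frac13)R(0)$. This vanishes at $t=-\frac13$, in agreement with the value found in \cite{gv16} for the gluing of a Burns metric.
\end{rem}

\section{Approximate metrics and weighted H\"older spaces}\label{sec approx}

Our construction depends on a large integer $N$ and on parameters $(a,b,c)$ in a compact set $\mathcal K\subset(0,\infty)^3$, which is chosen in Section \ref{sec end}. We set
$$d:=2\pi/N,\qquad \beta:=1/20,$$
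and we fix $\alpha\in(0,1)$. Constants may depend on $t$, $k$, $\mathcal K$ and on the number of derivatives involved. They never depend on $N$ or on $(a,b,c)$.

\subsection{The configuration of bubbles}

Near a great circle of $\Sph^4\subset\mathbb C\times\RR^3$, we use the coordinates $x=(x_1,y)$, with $x_1\in\RR/2\pi\mathbb Z$ and $y=(x_2,x_3,x_4)$, for the point $(\sqrt{1-|y|^2}\,e^{ix_1},y)$. Let $H_-\simeq\mathbb Z_2^2$ be the group which changes the signs of an even number of the coordinates $x_1,x_2,x_4$. Let $H_+$ be generated by $H_-$ and the rotation of angle $2\pi/k$ in the plane $(x_3,x_4)$. Finally, let $G\subset SO(5)$ be generated by $H_+$ and the translation $x_1\mapsto x_1+d$. It has order $4kN$.

As linear groups of $\RR^4$, neither $H_+$ nor $H_-$ preserves a nonzero $2$-form. The vectors fixed by $H_-$ are the multiples of $e_3$, and $H_+$ fixes no nonzero vector because $k\geqslant2$.

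\begin{defn}[Gluing data]\label{data}
We set $p_+:=(0,0,0,0)$ and $p_-:=(\frac d2,0,cd,0)$. We define $\Sigma_\pm:=G\cdot p_\pm$ and $\Sigma:=\Sigma_+\cup\Sigma_-$. The gluing scales are given by
$$\epsilon_p^2:=ad^4\ \text{ for }p\in\Sigma_+,\qquad \epsilon_p^2:=bd^4\ \text{ for }p\in\Sigma_-.$$
We define two complex structures by $J_+e_1=e_2$, $J_+e_3=e_4$ and
$$J_-e_1=e_2,\ \ J_-e_3=-e_4\quad\text{if }t>0,\qquad\quad J_-e_1=e_4,\ \ J_-e_3=e_2\quad\text{if }t<0 .$$
\end{defn}

The set $\Sigma_+$ has $N$ points, $\Sigma_-$ has $kN$ points, and $J_+$ and $J_-$ induce opposite orientations. The coordinate vectors are orthogonal at $p_\pm$. Once normalized, they define normal coordinates $z$ of $g_o$ centered at $p_\pm$. In these coordinates, the stabilizer of $p_\pm$ in $G$ acts as the linear group $H_\pm$, which preserves $J_\pm$ up to sign.

Using $G$, we obtain at each $p\in\Sigma$ normal coordinates $z$ and a complex structure $\pm J_p$. We denote by $M$ the blow-up of $\Sph^4$ at all the points of $\Sigma$ for these complex structures. It carries an action of $G$, and it is diffeomorphic to $M_{N,k}$.

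Let $r_p$ be the $g_o$-distance to $p$, and $r_\Sigma:=\min_pr_p$. We fix $\kappa>0$ such that the balls $\{r_p\leqslant4\kappa d\}$ are disjoint. A ball of radius $s$ contains at most $C(1+s/d)$ points of $\Sigma$. Summing over dyadic annuli, we find at every point of $\Sph^4$
\begin{equation}\label{sum}
\sum_{p\,:\,r_p\geqslant s}r_p^{-m}\leqslant Cs^{-m}(1+s/d)\qquad\text{for all }s>0\text{ and }m\geqslant2 .
\end{equation}
We also fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we write $\chi_{p,s}:=\chi(r_p/s)$.

\subsection{Weighted norms}

Near $p$, our model is the metric $g_{b,p}:=g_e+\epsilon_p^2\gamma_{J_p}$, which the dilation $z\mapsto z/\epsilon_p$ identifies with $\epsilon_p^2g_b$. On the region where $r_p\geqslant\epsilon_p/2$ for all $p$, our model is $g_o$. At the scale
$$\rho:=(r_\Sigma^2+d^4)^{1/2},$$
these models have uniformly bounded geometry, and they are uniformly equivalent where $\epsilon_p/2\leqslant r_p\leqslant2\kappa d$. For a tensor $s$ and $x\in M$, we set
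$$|s|_{m,\alpha}(x):=\sum_{i\leqslant m}\rho(x)^i\sup|\nabla^is|+\rho(x)^{m+\alpha}[\nabla^ms]_\alpha .$$
The suprema and the seminorm are taken for a model metric, on the ball around $x$ whose radius is a fixed small multiple of $\rho(x)$.

\begin{defn}[The spaces $\mathcal X$ and $\mathcal Y$]
For a triple $U=(h,\xi,\mu)$ made of a symmetric $2$-tensor, a vector field and a real number, and for a symmetric $2$-tensor $f$, we define
$$\|U\|_{\mathcal X}:=\sup_M\big(|h|_{4,\alpha}+\rho^3|\xi|_{1,\alpha}\big)+|\mu|,\qquad \|f\|_{\mathcal Y}:=\sup_M\frac{\rho^4}{1+\rho/d}\,|f|_{0,\alpha}.$$
The spaces $\mathcal X$ and $\mathcal Y$ are the completions of the smooth $G$-invariant objects for these norms. We also use the pointwise quantity $|U|:=|h|_{4,\alpha}+\rho^3|\xi|_{1,\alpha}+\rho^4|\mu|$.
\end{defn}

By \eqref{sum}, the weight of $\mathcal Y$ is the one which controls $\sum_pr_p^{-4}$ away from the bubbles.

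For a metric $g$, let us write
$$F_g(U):=\cE(g+h)+\cL_\xi(g+h)+\mu(g+h)=\cE(g)+D_gU+Q_g(U),$$
where $D_gU:=P_gh+\cL_\xi g+\mu g$ is the linear part. In coordinates, $\cE(g)$ is a polynomial in $g$, $g^{-1}$ and the derivatives of $g$ of order at most $4$. After rescaling by $\rho$, we therefore have the pointwise estimates
\begin{align}
\rho^4\,|(D_g-D_{g'})U|_{0,\alpha}&\leqslant C\,|g-g'|_{4,\alpha}\,|U|,\label{lin est}\\
\rho^4\,|Q_g(U)-Q_g(U')|_{0,\alpha}&\leqslant C\,(|U|+|U'|)\,|U-U'|.\label{quad est}
\end{align}
They hold when $g$ and $g'$ are uniformly equivalent to a model and bounded for $|\cdot|_{4,\alpha}$, with $|U|$ and $|U'|$ small in \eqref{quad est}.

\subsection{The approximate metric}

The constant part of the field created at $p$ by the other bubbles is of order $d^2$, which is too large to be treated as an error. Constant tensors in the necks are also what motivates the decoupling norms of \cite{ozu2}. Here we remove them, together with the linear terms, by a change of gauge. If $h$ is a symmetric $2$-tensor which is $C^1$ near $p\in\Sph^4$, we set
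$$V_p(h):=\chi_{p,\kappa d}\Big(\tfrac12h_{ij}(p)z^j+\tfrac14(\partial_jh_{il}+\partial_lh_{ij}-\partial_ih_{jl})(p)\,z^jz^l\Big)\partial_i .$$
Since $g_o=g_e+O(|z|^2)$, the tensor $h-\cL_{V_p(h)}g_o$ vanishes at $p$ along with its first derivatives.

\begin{defn}[Approximate metric $g^A$]
Let $\gamma_p:=\chi_{p,1}\gamma_{J_p}$ in the normal coordinates at $p$. We set
$$\Gamma:=\sum_{p\in\Sigma}\epsilon_p^2\gamma_p,\qquad\Gamma_p:=\Gamma-\epsilon_p^2\gamma_p,\qquad V:=\sum_{p\in\Sigma}V_p(\Gamma_p).$$
On the ball $\{r_p\leqslant2\kappa d\}\subset\Sph^4$, we define the smooth tensor
$$S_p:=(g_o-g_e)+\Gamma_p-\cL_Vg_o .$$
The approximate metric is
$$g^A:=g_o+\Gamma-\cL_Vg_o-\sum_{p\in\Sigma}\chi_{p,\epsilon_p}S_p .$$
\end{defn}

On $\{r_p\leqslant2\kappa d\}$, we have
\begin{equation}\label{near p}
g^A=g_{b,p}+(1-\chi_{p,\epsilon_p})S_p .
\end{equation}
Hence $g^A$ is a smooth $G$-invariant tensor on $M$. The next lemma shows that it is a metric for large $N$.

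\begin{lem}\label{approx}
For every $m\geqslant0$, the following estimates hold.
\begin{enumerate}
\item On $\{r_p\leqslant2\kappa d\}$, we have $|\partial^mS_p|\leqslant Cd^{2-m}$ and $|\partial^mP_{g_e}S_p|\leqslant Cd^{-m}$.
\item On $\{r_p\leqslant\kappa d\}$, we have $|g^A-g_{b,p}|_{m,\alpha}\leqslant C\rho^2$.
\item Where $r_p\geqslant\epsilon_p$ for all $p$, we have $|g^A-g_o|_{m,\alpha}\leqslant Cd^4\rho^{-2}(1+\rho/d)$.
\item We have $\|\cE(g^A)\|_{\mathcal Y}\leqslant Cd^4$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $|\nabla^m\gamma_p|\leqslant Cr_p^{-2-m}$. Since $P_{g_e}\gamma_J=0$ away from the origin and $g_o-g_e=O(|z|^2)$, we also have
\begin{equation}\label{P gamma}
|\nabla^mP_{g_o}\gamma_p|\leqslant Cr_p^{-4-m}.
\end{equation}
On $\{r_p\leqslant2\kappa d\}$, \eqref{sum} then gives $|\partial^m\Gamma_p|\leqslant Cd^{2-m}$, hence $|\partial^mV|\leqslant Cd^{3-m}$, and $|\partial^mP_{g_o}\Gamma_p|\leqslant Cd^{-m}$. The first part of (1) follows. For the second part, we write
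$$P_{g_e}S_p=P_{g_e}(g_o-g_e)+P_{g_o}\Gamma_p+(P_{g_e}-P_{g_o})(\Gamma_p-\cL_Vg_o).$$
The $m$-th derivatives of the last term are $O(d^{-4-m}d^2d^2)$, which proves (1).

The $1$-jet of $S_p$ vanishes at $p$, so (1) gives $|\partial^mS_p|\leqslant Cr_p^{2-m}$. With \eqref{near p}, this proves (2). It also proves (3) where $r_\Sigma\leqslant2\kappa d$, because $\rho^2\leqslant Cd^4\rho^{-2}$ there. Elsewhere $g^A-g_o=\Gamma$, and (3) follows from \eqref{sum}.

For (4), we distinguish three regions. Where $r_p\leqslant3\epsilon_p$, we use $\cE(g_{b,p})=0$ and (2) to get $\rho^4|\cE(g^A)|_{0,\alpha}\leqslant C\rho^2\leqslant Cd^4$. Where $3\epsilon_p\leqslant r_p\leqslant\kappa d$, we expand at $g_{b,p}$ and replace $P_{g_{b,p}}$ by $P_{g_e}$. By \eqref{lin est}, \eqref{quad est} and (1),
$$\rho^4|\cE(g^A)|_{0,\alpha}\leqslant\rho^4|P_{g_e}S_p|_{0,\alpha}+C(d^4\rho^{-2})\rho^2+C\rho^4\leqslant Cd^4 .$$
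Where $r_\Sigma\geqslant\kappa d$, we expand at $g_o$. The linear term is $P_{g_o}\Gamma$, and $\rho^4|P_{g_o}\Gamma|_{0,\alpha}\leqslant Cd^4(1+\rho/d)$ by \eqref{P gamma} and \eqref{sum}. The quadratic term contributes $O(d^4)$, because $|g^A-g_o|_{4,\alpha}\leqslant Cd^2$ there.
\end{proof}

\section{The linearized operator on the model spaces}\label{sec models}

\subsection{The round sphere}

For a symmetric $2$-tensor $h$ on $\Sph^4$, let us set
$$\xi(h):=(1-\Delta)\dv h,\qquad\mu(h):=\int_{\Sph^4}\tr h,\qquad L_oh:=D_{g_o}\big(h,\xi(h),\mu(h)\big).$$

\begin{lem}\label{sphere}
For every $1<s<\infty$, the operator $L_o:W^{4,s}\to L^s$ is invertible.
\end{lem}
\begin{proof}
The operator $L_o$ is formally self-adjoint, and by \eqref{elliptic} it is elliptic up to a term of rank one. It is thus enough to show that a smooth $h$ with $L_oh=0$ vanishes.

The tensors $P_{g_o}h$, $\cL_{\xi(h)}g_o$ and $\mu(h)g_o$ are pairwise orthogonal in $L^2$, so each of them is zero. Pairing the second one with $h$ gives $\dv h=0$.

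Let us write $h=h_{TT}+ug_o+\cL_Yg_o$ with $h_{TT}$ a TT tensor. The trace of $P_{g_o}h=0$ shows that $R'h=-3\Delta u-12u$ is constant. So $u$ is the sum of a constant and of a first eigenfunction $u_1$. Since $u_1g_o=-\nabla^2u_1$, we may change $Y$ and assume that $u$ is constant. Then $P_{g_o}h_{TT}=0$.

The eigenvalues of $\Delta_L$ on the TT tensors of $\Sph^4$ are $l(l+3)+6$ for $l\geqslant2$ \cite{bou}. By \eqref{lin TT}, those of $P_{g_o}$ are
$$\big((l+1)(l+2)-12t\big)\,l(l+3),$$
and none is zero by \eqref{hyp t}. Hence $h=ug_o+\cL_Yg_o$. Finally, $\dv h=0$ forces $\cL_Yg_o=0$, and $\mu(h)=0$ forces $u=0$.
\end{proof}

\subsection{The Burns manifold}

Let $(J,H)$ be $(J_+,H_+)$ or $(J_-,H_-)$, and let $Z:=Z_J$. We denote by $C^{m,\alpha}_\nu$ the usual weighted H\"older spaces on $(Z,g_b)$. Their elements are $O(r^\nu)$ at infinity, and each derivative decays faster by one power of $r$.

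We use the following facts from the theory of elliptic operators on asymptotically Euclidean manifolds \cite{lm,mp}. Let $L$ be formally self-adjoint and elliptic of order $m$, and asymptotic to a homogeneous elliptic operator with constant coefficients. If $\nu\notin\mathbb Z$, then $L:C^{m,\alpha}_\nu\to C^{0,\alpha}_{\nu-m}$ is Fredholm, and its range is the annihilator of its kernel in $C^{m,\alpha}_{m-4-\nu}$. The kernel does not change when $\nu$ varies between two consecutive integers.

For the operator $X\mapsto\dv\cL_Xg_b$, this map is an isomorphism when $\nu\in(-2,0)$. This is the standard statement for the vector Laplacian: decaying solutions are Killing fields by integration by parts, and decaying Killing fields vanish, see \cite{co}.

\subsubsection*{Deformations by scaling and by translation}

Let $Y_0$ be a smooth $H$-invariant vector field on $Z$ equal to $r\partial_r$ for $r\geqslant1$. If $H=H_-$, let $Y_1$ be a smooth $H$-invariant vector field equal to $\partial_3$ for $r\geqslant1$. In what follows, the index $i$ takes the value $0$ if $H=H_+$, and the values $0$ and $1$ if $H=H_-$. The tensors
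$$v_0:=\cL_{Y_0}g_b-2g_b,\qquad v_1:=\cL_{Y_1}g_b$$
are in the kernel of $P_{g_b}$, and
\begin{equation}\label{vi}
v_0=-2\gamma_J,\qquad v_1=\partial_3\gamma_J\qquad\text{for }r\geqslant1 .
\end{equation}

\begin{defn}[Obstructions on the Burns manifold]
Let $X_i\in C^{2,\alpha}_{-1-i+\beta}$ be the solution of $\dv\cL_{X_i}g_b=-\dv v_i$. We set $\ob_i:=v_i+\cL_{X_i}g_b$.
\end{defn}

These tensors are smooth and $H$-invariant, and for all $m$ they satisfy
\begin{equation}\label{oi}
P_{g_b}\ob_i=0,\qquad\dv\ob_i=0,\qquad|\nabla^m\ob_i|=O(r^{-2-i+\beta-m}).
\end{equation}
The tensor $\ob_0$ is the counterpart of the scaling deformation of \cite[Section 8]{ozu2}.

\begin{lem}\label{coker}
The $\ob_i$ form a basis of the space of smooth $H$-invariant symmetric $2$-tensors $\ob$ such that $P_{g_b}\ob=0$, $\dv\ob=0$ and $|\nabla^m\ob|=O(r^{-\beta-m})$ for all $m$.
\end{lem}
\begin{proof}
Assume that $\sum_is_i\ob_i=0$. Then $Y:=\sum_is_i(Y_i+X_i)$ satisfies $\cL_Yg_b=2s_0g_b$, so $Y|W|=-2s_0|W|$. At a maximum of $|W|$, we find $s_0=0$. It follows that $Y(r^2)=0$, and looking far along the $z_3$-axis gives $s_1=0$. The $\ob_i$ are thus independent.

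Let now $\ob$ be as in the statement. By \eqref{identities}, the function $R'\ob$ is harmonic. It decays, so it vanishes. Since $R(g_b)=0$, \eqref{def E} then gives $B'\ob=0$.

We transfer this equation to $(\CP^2,\hat g)$. The tensor $\hat\ob:=(1+r^2)^{-2}\ob$ satisfies $|\hat\nabla^m\hat\ob|=O(\theta^{\beta-m})$. It therefore extends to a $C^{0,\beta}$ tensor vanishing at $q$. By conformal covariance, $B'_{\hat g}\hat\ob=0$ away from $q$. This also holds across $q$ in the sense of distributions, because cutting off a test tensor at distance $s$ from $q$ creates an error $O(s^\beta)$.

By Schauder theory, there is a $C^{1,\beta}$ vector field $Y$ on $\CP^2$, smooth away from $q$, such that $(\hat\ob-\cL_Y\hat g)^\circ$ is divergence-free. This TT distribution is annihilated by $B'_{\hat g}$, so it is smooth by \eqref{lin TT}. On the TT tensors of the Fubini--Study metric, we have $\Delta_L>\frac R2$ \cite{koi,gv15}. Hence \eqref{lin TT} yields
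$$(\hat\ob-\cL_Y\hat g)^\circ=0 .$$

The group $H$ acts isometrically on $\CP^2$, fixes $q$, and acts on $T_q\CP^2$ as it does on $\RR^4$. Subtracting a Killing field and averaging over $H$, we may assume that $Y(q)=0$ and that $Y$ is invariant. The traceless symmetric part of $\hat\nabla Y(q)$ vanishes because $\hat\ob(q)=0$, and its skew part vanishes by invariance. So $\hat\nabla Y(q)=-s_0\,\mathrm{Id}$ for some $s_0\in\RR$.

Near $q$, the field $Y_0=-\sin\theta\cos\theta\,\partial_\theta$ is smooth and has derivative $-\mathrm{Id}$ at $q$. Thus $Y-s_0Y_0$ is $O(\theta^{1+\beta})$ for $\hat g$, and its derivative is $O(\theta^\beta)$. Going back to $Z$, we obtain
$$\ob-s_0\ob_0=\cL_Xg_b+ug_b,\qquad|X|=O(r^{1-\beta}),\qquad|\nabla X|+|u|=O(r^{-\beta}),$$
with $X$ invariant. Applying $R'$ gives $\Delta u=0$, hence $u=0$ and $\dv\cL_Xg_b=0$.

By interior estimates and $g_b-g_e=O(r^{-2})$, the Euclidean expression $\dv\cL_Xg_e$ is $O(r^{-3-\beta})$. We cut off $X$ to obtain a field on $\RR^4$, and convolve this expression with the fundamental solution, which is homogeneous of degree $-2$. The result is $O(r^{-1-\beta})$. It differs from the cut-off of $X$ by an entire solution of sublinear growth, that is, by a constant vector. This vector is $H$-invariant. It is therefore $0$ if $H=H_+$, and of the form $s_1e_3$ if $H=H_-$.

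In the first case, $X$ is a decaying solution. In the second case, $X-s_1(Y_1+X_1)$ is one. Decaying solutions vanish, so $\ob=\sum_is_i\ob_i$.
\end{proof}

We fix smooth, compactly supported, $H$-invariant tensors $\tilde\ob_i$ with $\int_Z\langle\tilde\ob_i,\ob_j\rangle=\delta_{ij}$.

\begin{prop}\label{bubble}
There is a bounded linear map $f\mapsto(h,\xi,(\lambda_i)_i)$, defined on the $H$-invariant tensors $f\in C^{0,\alpha}_{\beta-4}$, where $h\in C^{4,\alpha}_\beta$ and $\xi\in C^{1,\alpha}_{\beta-3}$ are invariant and $\lambda_i\in\RR$, such that
$$P_{g_b}h+\cL_\xi g_b=f+\sum_i\lambda_i\tilde\ob_i .$$
It maps $C^\infty_c$ continuously to $C^\infty$.
\end{prop}
\begin{proof}
All tensors in this proof are $H$-invariant. By \eqref{elliptic}, the operator $L_bh:=P_{g_b}h+\cL_{\Delta\dv h}\,g_b$ is Fredholm from $C^{4,\alpha}_\beta$ to $C^{0,\alpha}_{\beta-4}$. Its range is the annihilator of its kernel $\mathcal N$ in $C^{4,\alpha}_{-\beta}$, which is finite-dimensional.

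To each smooth compactly supported pair $(h,\xi)$, we associate the linear form $\ob\mapsto\int\langle P_{g_b}h+\cL_\xi g_b,\ob\rangle$ on $\mathcal N$. An element on which all these forms vanish satisfies $P_{g_b}\ob=0$ and $\dv\ob=0$, so it is a combination of the $\ob_i$ by Lemma \ref{coker}. Every form on $\mathcal N$ which vanishes on the $\ob_i$ therefore comes from such a pair, and we can choose the pair linearly in the form.

Given $f$, we set $\lambda_i:=-\int\langle f,\ob_i\rangle$. The pairing with $f+\sum_i\lambda_i\tilde\ob_i$ vanishes on the $\ob_i$, and we let $(h',\xi')$ be the corresponding pair. Then $f+\sum_i\lambda_i\tilde\ob_i-P_{g_b}h'-\cL_{\xi'}g_b$ annihilates $\mathcal N$. It is thus equal to $L_bh''$ for a unique $h''$ in a fixed closed complement of the kernel of $L_b$. We take $h:=h'+h''$ and $\xi:=\xi'+\Delta\dv h''$. The last assertion follows from interior regularity for $L_b$.
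\end{proof}

\section{Resolution of the equation modulo obstructions}\label{sec res}

We identify objects near $p\in\Sigma$ with objects on $Z_{J_p}$ as follows. We use the dilation $z\mapsto z/\epsilon_p$, and we let $(h,\xi,f)$ on $Z_{J_p}$ correspond to $(\epsilon_p^2h,\epsilon_p^{-4}\xi,\epsilon_p^{-2}f)$ on $M$. By \eqref{identities}, this is compatible with the operators $D$ and $F$, provided that $\mu$ on $M$ is replaced by $\epsilon_p^4\mu$ on $Z_{J_p}$. Up to bounded factors, it preserves $|h|_{4,\alpha}$, $\rho^3|\xi|_{1,\alpha}$ and $\rho^4|f|_{0,\alpha}$, where $\rho$ is read as $1+r$ on $Z_{J_p}$.

\begin{defn}[Obstruction space]
For $\lambda=(\lambda^+_0,\lambda^-_0,\lambda^-_1)\in\RR^3$, we denote by $\tilde\ob(\lambda)$ the $G$-invariant tensor on $M$ which corresponds to $\lambda_0^+\tilde\ob_0$ near $p_+$, to $\lambda_0^-\tilde\ob_0+\lambda_1^-\tilde\ob_1$ near $p_-$, and vanishes away from the bubbles.
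\end{defn}

\subsection{An approximate inverse}

\begin{prop}\label{inverse}
For large $N$, there are bounded linear maps $\Pi:\mathcal Y\to\mathcal X$ and $\Lambda:\mathcal Y\to\RR^3$ such that
$$\|\Pi f\|_{\mathcal X}\leqslant Cd^{-1-2\beta}\|f\|_{\mathcal Y},\qquad\|D_{g^A}\Pi f-f-\tilde\ob(\Lambda f)\|_{\mathcal Y}\leqslant Cd^{1-2\beta}\|f\|_{\mathcal Y}.$$
\end{prop}
\begin{proof}
Let $f$ be smooth and invariant with $\|f\|_{\mathcal Y}\leqslant1$. We first solve on the bubbles, and then pass what is left to the sphere.

\emph{On the bubbles.} Seen on $Z_{J_p}$, the tensor $f_p:=\chi_{p,\kappa d/4}f$ is bounded in $C^{0,\alpha}_{-4}$, hence in $C^{0,\alpha}_{\beta-4}$. We apply Proposition \ref{bubble} at $p_+$ and $p_-$ and use the action of $G$. This gives pairs $(h_p,\xi_p)$ for all $p\in\Sigma$, and a vector $\Lambda f\in\RR^3$. We set
$$U_1:=\sum_p\chi_{p,\kappa d/2}\,(h_p,\xi_p,0).$$
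On the support of $U_1$, the radius on $Z_{J_p}$ is at most $C/d$, so $\|U_1\|_{\mathcal X}\leqslant Cd^{-\beta}$. Near $p$, we have
$$D_{g_{b,p}}U_1=f_p+\tilde\ob(\Lambda f)+w_p,$$
where $w_p$ is supported in $\{\kappa d/2\leqslant r_p\leqslant\kappa d\}$ and $\rho^4|w_p|_{0,\alpha}\leqslant Cd^{-\beta}$. By \eqref{lin est} and Lemma \ref{approx}(2),
\begin{equation}\label{step1}
\Big\|D_{g^A}U_1-\sum_p(f_p+w_p)-\tilde\ob(\Lambda f)\Big\|_{\mathcal Y}\leqslant Cd^{2-\beta}.
\end{equation}

\emph{On the sphere.} The tensor $f':=f-\sum_p(f_p+w_p)$ is supported in $\{r_\Sigma\geqslant\kappa d/4\}$, so we can view it on $\Sph^4$. It satisfies $|f'|_{0,\alpha}\leqslant Cd^{-1-\beta}\rho^{-3}$. For $\ell\geqslant\kappa d/4$, the set $\{r_\Sigma\leqslant\ell\}$ lies in a tube of radius $C\ell$ around the great circle, and has volume at most $C\ell^3$. If $s>1$ is defined by $3-3/s=\beta$, we deduce that
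$$\|f'\|_{L^s}\leqslant Cd^{-1-\beta}d^{3/s-3}=Cd^{-1-2\beta}.$$
Let $h':=L_o^{-1}f'$, which is $G$-invariant. Lemma \ref{sphere} and the embedding $W^{4,s}\subset C^0$ give $|h'|\leqslant Cd^{-1-2\beta}$. Schauder estimates on balls of radius comparable to $r_\Sigma+d$ then give
\begin{equation}\label{schauder}
(r_\Sigma+d)^m|\nabla^mh'|\leqslant Cd^{-1-2\beta}\quad\text{for }m\leqslant4,
\end{equation}
and the corresponding bound on the H\"older seminorm of $\nabla^4h'$.

The tensor $h'':=h'-\sum_p\cL_{V_p(h')}g_o$ also satisfies these bounds, and its $1$-jet vanishes on $\Sigma$. Since $P_{g_o}h''=P_{g_o}h'$, the triple $U':=(h'',\xi(h'),\mu(h'))$ solves $D_{g_o}U'=f'$. Where $r_p\geqslant\epsilon_p/2$ for all $p$, \eqref{schauder} and Taylor's formula give
\begin{equation}\label{U'}
|U'|\leqslant Cd^{-1-2\beta}\min(1,\rho^2/d^2).
\end{equation}
We define $U_2$ on $M$ by multiplying the first two components of $U'$ by $1-\sum_p\chi_{p,\epsilon_p}$. Then $\|U_2\|_{\mathcal X}\leqslant Cd^{-1-2\beta}$.

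Where $r_p\leqslant3\epsilon_p$, we have $f'=0$ and $\rho\leqslant Cd^2$, so $\rho^4|D_{g^A}U_2|_{0,\alpha}\leqslant Cd^{1-2\beta}$ by \eqref{U'}. Elsewhere, $D_{g^A}U_2-f'=(D_{g^A}-D_{g_o})U'$. By \eqref{lin est}, Lemma \ref{approx}(3) and \eqref{U'}, we get there
$$\frac{\rho^4}{1+\rho/d}\,|D_{g^A}U_2-f'|_{0,\alpha}\leqslant C\,d^4\rho^{-2}\cdot d^{-1-2\beta}\rho^2d^{-2}=Cd^{1-2\beta}.$$
In view of \eqref{step1}, the map $\Pi f:=U_1+U_2$ has the required properties.
\end{proof}

\subsection{The nonlinear problem}

\begin{thm}\label{modulo}
For large $N$ and all $(a,b,c)\in\mathcal K$, there are $U\in\mathcal X$ and $\lambda\in\RR^3$ such that
\begin{equation}\label{eq modulo}
F_{g^A}(U)=\tilde\ob(\lambda),\qquad\|U\|_{\mathcal X}\leqslant Cd^{3-2\beta}.
\end{equation}
For fixed $N$, the vector $\lambda$ depends continuously on $(a,b,c)$.
\end{thm}
\begin{proof}
It is enough to find a fixed point $f$ of
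$$T(f):=-\cE(g^A)-\big(D_{g^A}\Pi f-f-\tilde\ob(\Lambda f)\big)-Q_{g^A}(\Pi f),$$
and to set $U:=\Pi f$ and $\lambda:=\Lambda f$. By Lemma \ref{approx}(4), we have $\|T(0)\|_{\mathcal Y}\leqslant C_0d^4$ for some $C_0$. By Proposition \ref{inverse} and \eqref{quad est}, the Lipschitz constant of $T$ on the ball of radius $2C_0d^4$ of $\mathcal Y$ is at most
$$Cd^{1-2\beta}+Cd^4d^{-2-4\beta},$$
which tends to $0$. So $T$ is a contraction of this ball for large $N$, and \eqref{eq modulo} follows.

Let us now fix $N$. We identify the manifolds $M$ for different values of $c$ by a smooth family of equivariant diffeomorphisms. The maps $\Pi$ and $\Lambda$ are built from $L_o^{-1}$, from the maps of Proposition \ref{bubble}, and from cut-off functions and coordinates which depend smoothly on $(a,b,c)$. For smooth $f$, both $\Pi f$ and $\Lambda f$ are therefore continuous in $(a,b,c)$. By density and uniform boundedness, this remains true for every $f\in\mathcal Y$. Hence $T(f)$ is continuous in $(a,b,c)$ for each $f$. The contraction constant being uniform, the fixed point is continuous, and so is $\lambda$.
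\end{proof}

\section{Computation of the obstructions}\label{sec obs}

From now on, $U=(h,\xi,\mu)$ and $\lambda$ are given by Theorem \ref{modulo}. The notation $o(\cdot)$ refers to $N\to\infty$, uniformly on $\mathcal K$.

\subsection{The obstructions at one bubble}

We first show that the obstructions at $p$ are determined by $S_p$ to leading order.

\begin{prop}\label{one bubble}
Let $p=p_\pm$, and write $\epsilon:=\epsilon_p$, $J:=J_\pm$ and $\lambda_i:=\lambda_i^\pm$. Then
$$\lambda_0=8\pi^2\epsilon^2\,(\Omega_JS_p)(0)+o(d^4).$$
If $p=p_-$, we also have
$$\lambda_1=4\pi^2\epsilon^3\,(\partial_3\Omega_JS_p)(0)+o(d^5).$$
\end{prop}
\begin{proof}
We work on $Z_J$. Let $L:=d^{-3/4}$ and $\chi_L:=\chi(r/L)$. For large $N$, we have $2L<\kappa d/\epsilon$. Let $S$ be the tensor with components $(S_p)_{ij}(\epsilon z)$, and let $\tilde S:=(1-\chi(r))S$. By Lemma \ref{approx}, on $\{r\leqslant2L\}$ we have
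\begin{equation}\label{S bounds}
|\partial^mS|\leqslant Cd^4r^{2-m},\qquad|P_{g_e}S|\leqslant Cd^8 .
\end{equation}
By \eqref{near p}, equation \eqref{eq modulo} reads $F_{g_b}(\tilde S+h,\xi,\epsilon^4\mu)=\sum_j\lambda_j\tilde\ob_j$. We pair it with $\chi_L\ob_i$ and obtain
\begin{equation}\label{pairing}
\lambda_i=\int\langle P_{g_b}\tilde S,\chi_Lv_i\rangle+\int\langle P_{g_b}\tilde S,\chi_L\cL_{X_i}g_b\rangle+\int\langle P_{g_b}h+\cL_\xi g_b,\chi_L\ob_i\rangle+\int\langle\Theta,\chi_L\ob_i\rangle,
\end{equation}
where $\Theta$ is the sum of $\epsilon^4\mu g_b$ and of the nonlinear terms. Let us set
$$\eta_i:=d^{3-2\beta}L^{-2-i+\beta}.$$
Since $\beta=\frac1{20}$, we have $\eta_0\leqslant d^{4.3}$ and $\eta_1\leqslant d^{5.1}$, so that $\eta_i=o(d^{4+i})$.

\emph{The last three terms of \eqref{pairing}.} By \eqref{quad est}, \eqref{eq modulo} and \eqref{S bounds}, we have $|\Theta|\leqslant Cd^8+Cd^{6-4\beta}(1+r)^{-4}$. By \eqref{oi}, the fourth term is thus $O(d^8L^{2+\beta}+d^{6-4\beta})=o(d^5)$.

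We integrate the third term by parts. Since $P_{g_b}\ob_i=0$ and $\dv\ob_i=0$, only the annulus $A_L:=\{L\leqslant r\leqslant2L\}$ contributes. There, $|h|+L^3|\xi|\leqslant Cd^{3-2\beta}$, so this term is $O(\eta_i)$.

Since $P_{g_b}\tilde S$ is divergence-free, the second term equals $-2\int(P_{g_b}\tilde S)(\nabla\chi_L,X_i)$. On $A_L$, \eqref{S bounds} and $g_b-g_e=O(r^{-2})$ give $|P_{g_b}\tilde S|\leqslant Cd^8+Cd^4L^{-4}\leqslant Cd^4L^{-4}$. This term is therefore $O(d^4L^{-2-i+\beta})=O(\eta_i)$.

\emph{The first term of \eqref{pairing}.} Since $P_{g_b}v_i=0$, it equals $\int_{A_L}\langle S,P_{g_b}(\chi_Lv_i)\rangle$. Let $\bar v_0:=-2\gamma_J$ and $\bar v_1:=\partial_3\gamma_J$. These tensors are locally integrable on $\RR^4$, and they agree with $v_0$ and $v_1$ on $A_L$ by \eqref{vi}. Replacing $g_b$ by $g_e$ in the integral costs $O(d^4L^{-2-i})=O(\eta_i)$, and leaves us with
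$$\mathcal I_i:=\int_{A_L}\langle S,P_{g_e}(\chi_L\bar v_i)\rangle\,dz .$$
By Lemma \ref{source}(1), the distribution $P_{g_e}(\chi_L\bar v_i)$ on $\RR^4$ is the sum of its part supported in $A_L$ and of $P_{g_e}\bar v_i$, which is supported at the origin. Testing it against the smooth tensor $S$ gives
$$\mathcal I_i+\langle P_{g_e}\bar v_i,S\rangle=\int_{\RR^4}\langle\chi_L\bar v_i,P_{g_e}S\rangle\,dz=O(d^8L^2)=o(d^5).$$

We have shown that $\lambda_i=-\langle P_{g_e}\bar v_i,S\rangle+o(d^{4+i})$. By Lemma \ref{source}(1), the main term is $8\pi^2(\Omega_JS)(0)$ for $i=0$, and $4\pi^2(\partial_3\Omega_JS)(0)$ for $i=1$. It only remains to note that $(\Omega_JS)(z)=\epsilon^2(\Omega_JS_p)(\epsilon z)$.
\end{proof}

\subsection{The field of the other bubbles}

\begin{defn}[Interaction function]
With $I_{J,J'}$ as in \eqref{interaction}, we define for $c\geqslant0$
$$\phi(c):=\sum_{s\in\frac12+\mathbb Z}I_{J_+,J_-}(s,0,c,0).$$
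\end{defn}

\begin{prop}\label{reduced}
The obstructions satisfy
\begin{align*}
\lambda_0^-&=64\pi^2\,b\,d^4\,\big(3t-a\phi(c)+o(1)\big),\\
\lambda_0^+&=64\pi^2\,a\,d^4\,\big(3t-kb\phi(c)+o(1)\big),\\
\lambda_1^-&=-32\pi^2\,ab^{3/2}d^5\,\big(\phi'(c)+o(1)\big).
\end{align*}
\end{prop}
\begin{proof}
In the coordinates $x/d$, the metric $d^{-2}g_o$ converges smoothly to $g_e$ on compact subsets of $\RR^4$. The set $\Sigma_+$ becomes $\mathbb Ze_1$, and each of its points carries $\pm J_+$. The set $\Sigma_-$ becomes the union of the row $(\frac12+\mathbb Z)e_1+ce_3$, whose points carry $\pm J_-$, and of its images under the rotations of angles $2\pi j/k$ in the plane $(x_3,x_4)$. We denote by $\bar p$ the point of $\RR^4$ corresponding to $p$, and we set $m_p:=\epsilon_p^2/d^4\in\{a,b\}$. The rescaled normal coordinates at $p$ converge to Euclidean coordinates centered at $\bar p$.

Let $p=p_\pm$, and consider the tensor with components $d^{-2}(S_p)_{ij}(d\,z)$ on $\{|z|\leqslant\kappa\}$. We examine its three parts in $C^3$. The part coming from $g_o-g_e$ converges to $-\frac13(r^2g_e-z\otimes z)$. The part coming from $\cL_Vg_o$ is a Lie derivative of $g_e$ up to $O(d^2)$. The part coming from $\Gamma_p$ converges to
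$$\sum_{p'\neq p}m_{p'}\,\gamma_{J_{p'}}(z+\bar p-\bar p').$$
Indeed, each term converges, and by \eqref{sum} the points at distance at least $Ad$ contribute $O(1/A)$ uniformly in $N$.

By Lemma \ref{source}(2) and (3), we obtain in $C^1(\{|z|\leqslant\kappa\})$
$$(\Omega_{J_p}S_p)(d\,z)=24t-8\sum_{p'\in\Sigma_\mp}m_{p'}\,I_{J_p,J_{p'}}(z+\bar p-\bar p')+o(1),$$
where the sum runs over the limit configuration.

The function $I_{J,J'}$ is even, and symmetric in $J$ and $J'$. For $p=p_-$, the sum therefore equals $a\phi(c)$ at $z=0$, and its derivative along $e_3$ equals $a\phi'(c)$. For $p=p_+$, the rotations of the plane $(x_3,x_4)$ preserve $J_+$, so each of the $k$ rows contributes $b\phi(c)$ at $z=0$. We conclude by Proposition \ref{one bubble}.
\end{proof}

\section{Balanced configurations and critical metrics}\label{sec end}

\subsection{Choice of the radius of the rings}

The complex structure $J_-$ was chosen according to the sign of $t$ for the sake of the following lemma.

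\begin{lem}\label{radius}
The function $\psi:=\phi/t$ attains a positive maximum at some $c_*>0$. There are $0<c_1<c_*<c_2$ such that $\psi'(c_1)>0>\psi'(c_2)$, and $\psi>\frac12\psi(c_*)$ on $[c_1,c_2]$.
\end{lem}
\begin{proof}
At $z=(s,0,c,0)$, the product $\langle J_+z,J_-z\rangle$ equals $s^2-c^2$ if $t>0$, and $2sc$ if $t<0$. Hence
$$\phi(c)=\sum_s\frac{(s^2+c^2)^2-3(s^2-c^2)^2}{(s^2+c^2)^4}\ \text{ if }t>0,\qquad\phi(c)=\sum_s\frac{(s^2+c^2)^2-12s^2c^2}{(s^2+c^2)^4}\ \text{ if }t<0 .$$
In both cases $\psi$ is real-analytic, $\psi(0)<0$, and $\psi$ tends to $0$ at infinity. Each term is at most $2s^{-4}$ in absolute value. The terms with $|s|\geqslant\frac32$ thus contribute at most $2(\frac{\pi^4}3-32)<1$ in absolute value. At $c=\frac12$, the two terms with $s=\pm\frac12$ add up to $8$ if $t>0$, and to $-16$ if $t<0$. So $\psi(\frac12)>0$, and $\psi$ has a positive maximum at some $c_*>0$. Since $\psi$ is analytic and not constant, any $c_1<c_*<c_2$ close enough to $c_*$ will do.
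\end{proof}

We can now specify our set of parameters:
$$a_*:=\frac3{\psi(c_*)},\qquad b_*:=\frac{a_*}k,\qquad\mathcal K:=\big[\tfrac12a_*,2a_*\big]\times\big[\tfrac12b_*,2b_*\big]\times[c_1,c_2].$$

\subsection{Existence of critical metrics}

\begin{thm}\label{main}
Let $t$ satisfy \eqref{hyp t} and let $k\geqslant2$. There is $N_0$ such that for all $N\geqslant N_0$, the manifold $M_{N,k}$ carries a smooth critical metric $g_N$ of $\cB_t$ which has scalar curvature $12$ and is neither Einstein nor Bach-flat.
\end{thm}
\begin{proof}
By Theorem \ref{modulo} and Proposition \ref{reduced}, the three obstructions are, up to nonvanishing factors, continuous functions on $\mathcal K$ which converge uniformly to
$$3-a\psi(c),\qquad3-kb\psi(c),\qquad\psi'(c).$$
By Lemma \ref{radius}, the first limit is positive on the face $a=\frac12a_*$ and negative on the face $a=2a_*$. The same holds for the second limit on the faces $b=\frac12b_*$ and $b=2b_*$, and for the third on the faces $c=c_1$ and $c=c_2$. For large $N$, the Poincar\'e--Miranda theorem therefore provides a point of $\mathcal K$ at which $\lambda=0$.

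At this point, $g:=g^A+h$ satisfies $\cE(g)+\cL_\xi g+\mu g=0$. By Lemma \ref{gauge}, it is critical for $\cB_t$, has constant scalar curvature, and is smooth for the atlas of harmonic coordinates. This atlas is $C^1$-compatible with the original one, so it defines a manifold diffeomorphic to $M_{N,k}$.

By Lemma \ref{approx}(3) and \eqref{eq modulo}, $g$ converges to $g_o$ in $C^4$ on compact sets away from the great circle. Its scalar curvature thus tends to $12$, and we obtain $g_N$ by multiplying $g$ by a constant tending to $1$. By Lemma \ref{approx}(2) and \eqref{eq modulo}, $\epsilon_p^{-2}g$ converges to $g_b$ in $C^4$ on compact subsets of $Z_{J_p}$. Since $E(g_b)\not\equiv0$, the metric $g_N$ is not Einstein for large $N$. Finally, $B(g_N)=24tE(g_N)\not\equiv0$.
\end{proof}

\begin{cor}\label{cor Rm}
Let $k\geqslant2$ and let $N$ be large. Each of the functionals $\int|\Rm|^2$ and $\int|\Ric|^2$ has a critical metric on $M_{N,k}$ which has constant positive scalar curvature and is not Einstein. If $k\geqslant6$, then $M_{N,k}$ carries no Einstein metric. If $k\geqslant9$, then $\int|\Rm|^2$ has no minimizer on $M_{N,k}$.
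\end{cor}
\begin{proof}
The Chern--Gauss--Bonnet formula gives
$$\int|\Rm|^2=2\cB_{1/6}-32\pi^2\chi,\qquad\int|\Ric|^2=\tfrac12\cB_{2/3}-16\pi^2\chi,$$
and both $\frac16$ and $\frac23$ satisfy \eqref{hyp t}. So Theorem \ref{main} applies. The last two assertions follow from the Hitchin--Thorpe inequality and from the theorem of \cite{leb} quoted in the introduction.
\end{proof}

\subsection{The limit $N\to\infty$}

\begin{prop}\label{limit}
For fixed $t$ and $k$, the manifolds $(M_{N,k},g_N)$ converge to $(\Sph^4,g_o)$ in the Gromov--Hausdorff sense. Moreover, there is $C$ independent of $N$ such that all smooth functions $u$ satisfy
$$\|u\|_{L^4(g_N)}\leqslant C\big(\|\nabla u\|_{L^2(g_N)}+\|u\|_{L^2(g_N)}\big).$$
\end{prop}
\begin{proof}
On $\{r_\Sigma\geqslant d^{3/2}\}$, we have $|g_N-g_o|=o(1)$ by Lemma \ref{approx}(3) and \eqref{eq modulo}. In both $M$ and $\Sph^4$, the complement of this set has $(k+1)N$ components. These components and their boundaries have diameter $O(d^{3/2})$. Making a path go around all of them thus increases its length by $O(d^{1/2})$, which proves the convergence.

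The metric $g_N$ is uniformly equivalent to $g_o$ on $M':=\{r_p\geqslant\epsilon_p\text{ for all }p\}$, and to $g_{b,p}$ on $K_p:=\{r_p\leqslant2\epsilon_p\}$. Let $A_p:=K_p\cap M'$. We extend $u|_{M'}$ to $\Sph^4$ by reflecting it across each sphere $\{r_p=\epsilon_p\}$ and interpolating with its mean value on $A_p$. By the Poincar\'e inequality on $A_p$, this multiplies the $L^2$-norms of $u$ and $\nabla u$ by at most a fixed constant. The Sobolev inequality of $\Sph^4$ then bounds $\|u\|_{L^4(M')}$. By scale invariance, we also have
$$\|u\|_{L^4(K_p)}\leqslant C\big(\|\nabla u\|_{L^2(K_p)}+\|u\|_{L^4(A_p)}\big).$$
We conclude by summing the fourth powers over $p$.
\end{proof}

Our construction relies on a large symmetry group, which restricts the Betti numbers that we reach. We do not know whether this restriction is only due to the method.

\begin{quest}
Does $j\CP^2\#l\overline{\CP}{}^2$ carry a critical metric of $\int|\Rm|^2$ for all $j,l\geqslant0$?
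\end{quest}

\end{document}
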